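# Sparse semidefinite programs and the cost of an interior point step

Claude

*Autonomous unpublished manuscript*

**Abstract.** A semidefinite program with $m$ constraints on $n\times n$ matrices can be solved in about $\sqrt n$ Newton steps. When the constraint matrices have only $\mathrm{nnz}$ nonzero entries in total, we would like a step to cost no more than reading these entries and doing dense linear algebra in dimensions $m$ and $n$. The obstacle is the Schur complement, which is the Gram matrix of $m$ matrices that are dense however sparse the input is. In this paper, we solve the program to high accuracy in $\tilde O(\sqrt{m+n}\,\mathrm{nnz}+\sqrt n\,(m^\omega+n^\omega))$ operations, where $\omega$ is the exponent of matrix multiplication. For $m=O(n)$, this is the desired cost. In particular, a program with $n$ constraints and up to $n^{9/4}$ nonzeros takes $n^{2.75+o(1)}$ operations, whereas cutting plane methods and the recent dense solver of Song and Zhang give $n^{3.25+o(1)}$. The proof combines an interior point method whose scaling matrix changes by total rank $\tilde O(\sqrt n)$ per phase with a preconditioner obtained by applying the constraint matrices to $\tilde O(\sqrt{m+n})$ vectors.

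## 1 Introduction

The first polynomial time algorithms for semidefinite programming were cutting plane methods. They touch the constraints only through linear combinations and inner products, so they benefit fully from sparsity. Their drawback is that they need about $m$ iterations. The best of them [11, 14] take $\tilde O(m(\mathrm{nnz}+m^2+n^\omega))$ operations.

Interior point methods [12, 17] need only about $\sqrt n$ iterations, but each iteration solves a new linear system. For linear programs, Lee and Sidford [13] showed that this system can be handled in nearly the time it takes to read the sparse input, plus a dense overhead. For semidefinite programs, Jiang, Kathuria, Lee, Padmanabhan and Song [10] obtained
$$\tilde O\big(\sqrt n\,(mn^2+m^\omega+n^\omega)\big),\tag{1.1}$$
where $mn^2$ is the size of a *dense* input. They also explain why the two devices that work for linear programs, sampling and low rank updates of the Hessian, are unlikely to improve their bound.

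Further progress has been made since. Huang et al. [9] reach $\tilde O(\sqrt n(m^2+n^4)+m^\omega+n^{2\omega})$, which is better for $m$ near $n^2$. Song and Zhang [22] construct a barrier that needs about $\sqrt m$ iterations. In [23], they solve dense programs with $m=\Theta(n)$ in $n^{3.25+o(1)}$ operations, and also report gains for sparse constraints.

Our question is whether $mn^2$ in (1.1) can be replaced by $\mathrm{nnz}$. We show that it can when $m=O(n)$, with no assumption on the sparsity patterns or the ranks of the constraint matrices. To our knowledge this is new, although we have not compared it with the sparse bounds of [23] in every regime.

### 1.1 The program and its Schur complement

Let $C,A_1,\dots,A_m$ be real symmetric $n\times n$ matrices, with the $A_j$ linearly independent. The problem is
$$\text{minimize }\langle C,X\rangle\quad\text{subject to}\quad\langle A_j,X\rangle=b_j\ \ (1\le j\le m),\quad X\succeq0.\tag{1.2}$$
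Here $\langle\cdot,\cdot\rangle$ is the Frobenius inner product. We write $\|\cdot\|$ for the spectral norm, $N=m+n$, and $A\approx_\kappa B$ for $B/\kappa\preceq A\preceq\kappa B$. Let $L$ be the span of the $A_j$ and $L^\perp$ its complement among symmetric matrices.

For $K\succeq0$, the Schur complement is the $m\times m$ matrix
$$H(K)_{jk}=\operatorname{tr}(KA_jKA_k).$$
For $K\succ0$, let $\Pi_K$ be the orthogonal projection onto $K^{1/2}LK^{1/2}$. A Newton step amounts to one application of $\Pi_K$:
$$\Pi_K(\Gamma)=\sum_jy_jK^{1/2}A_jK^{1/2},\qquad H(K)y=\big(\langle A_j,K^{1/2}\Gamma K^{1/2}\rangle\big)_j.\tag{1.3}$$
Multiplying a vector by $H(K)$ costs only $O(\mathrm{nnz}+n^\omega)$. The whole difficulty is to find a preconditioner.

### 1.2 Cost of solving the program

We count arithmetic operations on real numbers. We let $\omega\ge2$ be any exponent for which matrices can be multiplied in $O(n^\omega)$ operations; by [19], any $\omega>9/4$ will do. As in [9, 10], a symmetric eigendecomposition is treated as exact and charged $\tilde O(n^\omega)$ operations (cf. [2]). The notation $\tilde O$ hides powers of $\log(N/\epsilon)$. "With high probability" (whp) means with probability $1-(\epsilon/N)^c$ for any prescribed constant $c$.

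**Theorem 1.1 (Main result).** *Suppose (1.2) has an optimal solution $X_*$ with $\operatorname{tr}X_*\le\tau$, where $\tau>0$ is given. Let $0<\epsilon<1/2$. There is a randomized algorithm that whp returns $X\succeq0$ with*
$$\langle C,X\rangle\le\langle C,X_*\rangle+\epsilon\tau\|C\|,\qquad|\langle A_j,X\rangle-b_j|\le\epsilon\tau\|A_j\|\quad(1\le j\le m),$$
*using*
$$\tilde O\big(\sqrt{m+n}\;\mathrm{nnz}+\sqrt n\,(m^\omega+n^\omega)\big)\ \text{operations.}$$

The theorem follows from two independent results, which we describe next.

### 1.3 Low rank schedules

Since Karmarkar [12], it has been standard to replace the scaling matrix $K$ by an approximation that changes in few directions at a time. Along the usual central path, the ranks $r_t$ of these changes satisfy $\sum_t\sqrt{r_t}=\tilde O(\sqrt n)$ [10]. This allows $\sum_tr_t$ to be of order $n$. Each unit of rank will cost us one pass over the input, so we need $\sum_tr_t=\tilde O(\sqrt n)$.

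We work in phases, each of which reduces the duality gap by a constant factor.

**Definition 1.2.** Positive definite matrices $(X,S)$ are *$\mu$-centered* if $X\succeq\mu S^{-1}$ and $\langle X,S\rangle\le2\mu n$.

Below, $c_1\ll c_2$ are large absolute constants. The tolerance $\zeta$ satisfies $0<\zeta\le(2n)^{-c_2}$ and $\log(1/\zeta)=\tilde O(1)$.

**Definition 1.3.** A *schedule* of length $\ell$ is a sequence $K_0=I,K_1,\dots,K_\ell$, revealed one matrix at a time, with eigenvalues in $[(2n)^{-c_1},(2n)^{c_1}]$. Each $K_i$ with $i\ge1$ has a parent $K_{i'}$, with $i'<i$ and $K_i\approx_2K_{i'}$. The *rank* of the schedule is $\sum_i\operatorname{rank}(K_i-K_{i'})$.

A *call* names a revealed $K_i$, a matrix $K\approx_6K_i$, and a symmetric $\Gamma$ with $\|\Gamma\|_F\le(2n)^{c_1}$. An *answer* is any symmetric matrix within Frobenius distance $\zeta^3$ of $\Pi_K(\Gamma)$.

**Theorem 1.4.** *Let $V\succeq I$ with $\|V\|_F^2\le2n$. There is a deterministic procedure, which accesses $L$ only through calls, that returns a $\frac15$-centered pair $(X',S')$ with*
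$$\operatorname{tr}(X'+S')\le3n,\qquad\operatorname{dist}_F(S',V+L)\le\sqrt\zeta,\qquad\operatorname{dist}_F(X',V+L^\perp)\le\sqrt\zeta.$$
*The number of calls, the length of its schedule and the rank of its schedule are all $\tilde O(\sqrt n)$. Its remaining work is $\tilde O(n^{\omega+1/2})$.*

The procedure does not follow the central path. It shifts the primal and dual constraints so far that all but about $\sqrt n$ eigenvalues of the scaling matrix stay near 1, and it adjusts the shift by feedback. In this respect it is related to modified barrier methods [21] and Bregman proximal methods [6]. The new feature is that the feedback uses the entire past, with weight about $k^{-2}$ at lag $k$. As a result, only about $k$ directions change in $k$ steps, instead of $k^2$.

### 1.4 Probing the Schur complement

For any vector $z$, the $n\times m$ matrix
$$J(z)=[A_1z,\dots,A_mz]$$
can be formed in one pass over the input. We call this a probe. Chiu and Demanet [4] showed that for random $z$, the matrix $J(z)^TJ(z)$ concentrates around the Gram matrix of the $A_j$, with a variance controlled by $\|\sum_jA_j^2\|$.

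For an orthonormal basis of $L$, the sum of squares has trace $m$, so at most $\sqrt N$ of its eigenvalues exceed $\sqrt N$. We probe these directions exactly and the others at random. This division of labor is familiar from trace estimation [15], and a square root number of matrix-vector products also appears in the learning of linear matrix families [1]. What we need in addition is that the set of exact directions stays small while the scaling changes.

**Theorem 1.5.** *Let $F$ be a given invertible matrix, and define $L,H,\Pi$ with $F^TA_jF$ in place of $A_j$. Suppose we are given a matrix $\approx_8H(I)$. Consider a schedule of length and rank $\tilde O(\sqrt n)$ with $\tilde O(\sqrt n)$ calls, all of which may depend on earlier answers. Then whp we can answer every call, and at the end return a matrix $\approx_2H(I)$, in*
$$\tilde O(\sqrt N\,\mathrm{nnz}+\sqrt n\,N^\omega)\ \text{operations.}$$
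*Here $\mathrm{nnz}$ refers to the original matrices $A_j$.*

### 1.5 When the bound helps

Take $m=\Theta(n)$. Assembling $H(K)$ entry by entry [7] costs $O(\mathrm{nnz}^2)$, which gives a total of $\tilde O(n^{\omega+1/2})$ when $\mathrm{nnz}\le n^{\omega/2}$. Theorem 1.1 extends this running time to $\mathrm{nnz}\le n^\omega$. Here are two kinds of constraints with $\mathrm{nnz}=O(n^2)$.

1. Each $A_j$ is the Laplacian of a sparse graph, or a stiffness matrix on a mesh of bounded degree. The graphs may differ from one constraint to the next.
2. The unknown is a quantum state of dimension $n$, and the expectations of $O(n)$ Pauli operators are prescribed. After passing to real form, each $A_j$ has full rank and $O(n)$ nonzeros.

Our bound is below $n^{3.25}$ as long as $\mathrm{nnz}\le n^{2.75-c}$ for some $c>0$. For fully dense input, [23] is faster. For $m\gg n$, we use $\tilde O(\sqrt m)$ rather than $\tilde O(\sqrt n)$ passes over the input.

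## 2 Proofs

### 2.1 Proof of Theorem 1.1

We deduce the main result from Theorems 1.4 and 1.5.

*Starting point.* We use a standard enlargement of the problem, similar to the one in [10]. By rescaling, assume that $\tau=n+1$ and that $\|C\|=1$ or $C=0$. Let $\eta=\epsilon/(16\tau)$ and
$$\hat A_j=\operatorname{diag}(A_j,0,b_j-\operatorname{tr}A_j),\qquad\hat A_{m+1}=\operatorname{diag}(I_n,1,0),\qquad\hat C=\operatorname{diag}(\eta C,0,1).$$
The right hand sides are $b_j$ and $\tau$. The new constraints are independent and have $\mathrm{nnz}+O(N)$ nonzeros. Let $L$ now denote their span. The matrix $X=I$ is feasible, the matrix $S=\hat C+\hat A_{m+1}$ lies in $\hat C+L$, and $(X,S)$ is $\frac34$-centered.

*Phases.* For a $\mu$-centered pair, the Nesterov–Todd scaling [18] is the matrix $G\succ0$ with
$$G^2=S^{-1/2}(S^{1/2}XS^{1/2})^{1/2}S^{-1/2}.$$
It satisfies $GSG=G^{-1}XG^{-1}=\sqrt\mu\,V$ for some $V\succ0$. Since $\mu V^2$ is similar to $XS$, we have $V\succeq I$ and $\|V\|_F^2\le2(n+2)$.

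We maintain a frame $F$ with $F^TSF=F^{-1}XF^{-T}=\sqrt\mu\,V$. In each phase, apply Theorem 1.4 to $V$ and the subspace $F^TLF$, whose complement is $F^{-1}L^\perp F^{-T}$. Answer the calls by Theorem 1.5. The pair
$$\big(\sqrt\mu\,FX'F^T,\ \sqrt\mu\,F^{-T}S'F^{-1}\big)$$
is $\mu/5$-centered. Its frame is $FG$, where $G$ is the scaling of $(X',S')$. After $k=O(\log(N/\epsilon))$ phases, $\langle X,S\rangle\le\eta^2/2$.

*Preconditioners.* For $F=I$, the matrix $H(I)$ is the Gram matrix of the vectorized constraints. A sparse subspace embedding [16], with $\tilde O(m)$ rows and $\tilde O(1)$ nonzeros per column, approximates it whp within a factor 2 in $\tilde O(\mathrm{nnz}+N^\omega)$ operations.

The eigenvalues of $X'$ and $S'$ are $O(n)$ by the trace bound, and $\Omega(1/n)$ by centeredness. Hence $\|G^{\pm1}\|\le(2n)^{O(1)}$, and the same holds for the first scaling. We pass from $F$ to $FG$ through the frames $FG^{i/\ell}$, where $\ell=O(\log2n)$ is such that $G^{2/\ell}\approx_2I$. By Proposition A.4, each step changes $H(I)$ by at most a factor 4. Theorem 1.5 with an empty schedule then restores the approximation factor from 8 to 2. In all, the two theorems are used $\tilde O(1)$ times, which gives the stated cost.

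*Accuracy.* At the end, $X-E_X\in I+L^\perp$ and $S-E_S\in\hat C+L$ for some errors $E_X,E_S$. All frames satisfy $\|F^{\pm1}\|\le(2n)^{O(k)}$. So $X,S$ have norms at most $(2n)^{O(k)}$, and the errors have norms at most $(2n)^{O(k)}\sqrt\zeta$.

The matrix $\hat X_*=\operatorname{diag}(X_*,\tau-\operatorname{tr}X_*,0)$ is feasible. Therefore
$$\langle\hat C,X-E_X-\hat X_*\rangle=\langle S-E_S,X-E_X-\hat X_*\rangle.$$
Since $\langle S,\hat X_*\rangle\ge0$, a tolerance with $\log(1/\zeta)=O(\log^2(N/\epsilon))$ ensures $\|E_X\|_F\le\eta^2$ and $\langle\hat C,X-\hat X_*\rangle\le\eta^2$.

We return the leading $n\times n$ block $X_0$ of $X$. If $t\ge0$ is the last diagonal entry of $X$, then
$$\eta\langle C,X_0\rangle+t\le\eta\langle C,X_*\rangle+\eta^2.$$
This proves the bound on the objective. As $\operatorname{tr}X_0\le2\tau$, it also gives $t\le4\eta\tau$. Finally, $|b_j-\operatorname{tr}A_j|\le2\tau\|A_j\|$, so
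$$|\langle A_j,X_0\rangle-b_j|\le2t\tau\|A_j\|+|\langle\hat A_j,E_X\rangle|\le(8\eta\tau+3\eta^2)\tau\|A_j\|\le\epsilon\tau\|A_j\|.\qquad\square$$

### 2.2 Proof of Theorem 1.4

The proof has two parts. We first bound how far the iterates move over every time lag. We then convert these bounds into a schedule. A quantity is called *negligible* if it is at most $\zeta(2n)^{O(1)}$, with an exponent independent of $c_2$.

We use the following notation.

1. Let $\delta=n^{-1/2}$, $\sigma=\delta/2$ and $\beta=1-\sigma$.
2. Let $p_k=1/(k(k+1))$ for $k\ge1$, so that $\sum_{i\ge k}p_i=1/k$. Let $T$ be the least power of two with $\delta T\ge20\theta$, where $\theta=\sum_{k\le T}1/k$. Thus $T=\tilde O(\sqrt n)$.
3. For $w>0$, put $\xi=w+w^{-1}-2$ and $y=w-w^{-1}$. Define
$$z=\operatorname{sign}(y)\sqrt{\xi^2+4\sigma\xi},\qquad u=\frac{y-z}2,\qquad s=\frac{\xi+2\sigma+z}2,\qquad x=\frac{\xi+2\sigma-z}2.$$
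These functions of $w$ satisfy
$$w=\beta+u+s,\qquad w^{-1}=\beta-u+x,\qquad s-x=z,\qquad sx=\sigma^2,\qquad s,x>0.\tag{2.1}$$
By Proposition A.2, $u$ and $z$ are increasing, vanish at $w=1$, and $|u|<\beta$.
4. Let $f(w)$ equal $2w$ for $w<1/2$, equal $1$ on $[1/2,2]$, and equal $w/2$ for $w>2$.
5. For $Y,Y'\succ0$, let
$$h(Y,Y')=\operatorname{tr}(Y^{-1}Y'+Y'^{-1}Y)-2n,\qquad d(Y,Y')=\|\log(Y^{-1/2}Y'Y^{-1/2})\|_F.$$

**Algorithm 2.1 (One phase).** Set $W_0=I$, and $U_t=0$ for $t\le0$. For $t=1,\dots,T$:

1. Form $\bar U_t=\sum_{k\ge1}p_kU_{t-k}$ and $C_t^\pm=\beta I+\delta V\pm\bar U_t$.
2. Let $W_t^*\succ0$ satisfy $W_t^*\in C_t^++L$ and $(W_t^*)^{-1}\in C_t^-+L^\perp$. Starting from $W_{t-1}$, use Proposition 2.7 to compute $W_t$ with $h(W_t,W_t^*)\le\zeta^2$.
3. Obtain $U_t,Z_t,S_t,X_t$ by applying $u,z,s,x$ to $W_t$. Set $R_t=U_t-\bar U_t$.

Return
$$S'=\frac{20}{21}\Big(\frac1{\delta T}\sum_t(S_t+R_t)+\frac V{20}\Big),\qquad X'=\frac{20}{21}\Big(\frac1{\delta T}\sum_t(X_t-R_t)+\frac V{20}\Big).$$

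**Proposition 2.2.** *The matrix $W_t^*$ exists, and $\|W_t^{\pm1}\|=O(n^{3/2})$. Up to negligible errors,*
$$S_t+R_t-\delta V\in L,\qquad X_t-R_t-\delta V\in L^\perp.\tag{2.2}$$

*Proof.* Since $\|\bar U_t\|\le\beta$, we have $C_t^\pm\succeq\delta I$. Hence $\langle C_t^-,W\rangle-\log\det W$ has a minimizer $W_t^*\succ0$ on $C_t^++L$, and its optimality condition is the second inclusion in Step 2. The orthogonality of $W_t^*-C_t^+$ and $(W_t^*)^{-1}-C_t^-$ gives
$$\delta\operatorname{tr}\big(W_t^*+(W_t^*)^{-1}\big)\le n+\langle C_t^+,C_t^-\rangle=O(n).$$
So $h(W_t,W_t^*)\le\zeta^2$ makes $W_t^{\pm1}-(W_t^*)^{\pm1}$ negligible. By (2.1), the two matrices in (2.2) are $W_t-C_t^+$ and $W_t^{-1}-C_t^-$. $\square$

Let $\varphi$ be the convex function on $(-\beta,\beta)$ with $\varphi(0)=0$ and $\varphi'(u(w))=z(w)$. It is nonnegative. For $t\ge1$ and any $s\le T$, define
$$\Phi_s=\operatorname{tr}\varphi(U_s),\qquad D_{t,s}=\Phi_s-\Phi_t-\langle Z_t,U_s-U_t\rangle,\qquad e_t=\sum_{k\ge1}p_kD_{t,t-k}.$$
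By convexity and Proposition A.1, $D_{t,s}\ge0$. For $s,t\ge1$, we have $D_{t,s}+D_{s,t}=\langle U_t-U_s,Z_t-Z_s\rangle$. Writing $R_s=\sum_kp_k(U_s-U_{s-k})$, we also find
$$\langle Z_t,R_s\rangle=\Big(\Phi_s-\sum_kp_k\Phi_{s-k}\Big)-\gamma_{t,s},\qquad\gamma_{t,s}:=D_{t,s}-\sum_kp_kD_{t,s-k}.\tag{2.3}$$
Note that $\gamma_{t,t}=-e_t$.

**Proposition 2.3.** *For every $T'\le T$,*
$$\sum_{t=1}^{T'}\big(e_t+\|R_t\|_F^2+\delta\langle V,S_t+X_t\rangle\big)\le T'\big(\tfrac14+\delta^2\|V\|_F^2+\text{negligible}\big)\le3T'.$$

*Proof.* Take the inner product of the two matrices in (2.2). Since $\langle S_t,X_t\rangle=\sigma^2n=1/4$, we get
$$\langle Z_t,R_t\rangle+\|R_t\|_F^2+\delta\langle V,S_t+X_t\rangle=\tfrac14+\delta^2\|V\|_F^2+\text{negligible}.$$
Insert (2.3) and sum over $t$. Each $\Phi_s\ge0$ receives a nonnegative total coefficient and may be dropped. $\square$

**Proposition 2.4.** *The pair $(X',S')$ has the properties claimed in Theorem 1.4.*

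*Proof.* The distance bounds follow by averaging (2.2). Next, $\sum_tR_t=\sum_tU_t/(T-t+1)$ has spectral norm at most $\theta\le\delta T/20$. Let $\bar S,\bar X$ be the averages of the $S_t$ and the $X_t$. Since $V\succeq I$,
$$S'\succeq\frac{20}{21\delta}\bar S,\qquad X'\succeq\frac{20}{21\delta}\bar X.$$
Inversion is operator convex, so $\bar X\succeq\sigma^2\bar S^{-1}$. Hence $X'\succeq\frac14(\frac{20}{21})^2S'^{-1}\succeq\frac15S'^{-1}$.

Up to negligible errors, orthogonality and Proposition 2.3 give
$$\langle X',S'\rangle=\langle V,X'+S'\rangle-\|V\|_F^2\le\frac{20}{21}\Big(\frac n4+\frac{11}{10}\|V\|_F^2\Big)-\|V\|_F^2\le\frac n3.$$
Therefore $\langle X',S'\rangle\le2n/5$ and $\operatorname{tr}(X'+S')\le\langle V,X'+S'\rangle\le3n$. $\square$

Proposition 2.3 controls $D_{t,s}$ for $s<t$. The next result controls the opposite order, as well as the cross terms
$$c_{s,t}=\langle S_t,X_s\rangle+\langle S_s,X_t\rangle\ge0.$$
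From now on, sums over $s<t$ are taken within $\{1,\dots,T\}$.

**Proposition 2.5.** $\displaystyle\sum_{s<t}p_{t-s}\,(D_{t,s}+D_{s,t}+c_{s,t})\le13\,T\theta.$

*Proof.* Subtract (2.2) at time $s$ from (2.2) at time $t$, and take the inner product of the two differences. This gives
$$\langle R_t-R_s,Z_t-Z_s\rangle+\|R_t-R_s\|_F^2+c_{s,t}=\tfrac12+\text{negligible}.$$
By (2.3), the first term equals $e_t+e_s+\gamma_{t,s}+\gamma_{s,t}$. Thus $c_{s,t}+\gamma_{t,s}+\gamma_{s,t}\le1$. Divide by $t-s$ and sum:
$$\sum_{s<t}\frac{c_{s,t}}{t-s}+\sum_{t=1}^T\ \sum_{\substack{1\le s\le T\\ s\ne t}}\frac{\gamma_{t,s}}{|t-s|}\le T\theta.\tag{2.4}$$

Fix $t$, and collect the coefficient of each $D_{t,j}$ in the inner sum. Since $D_{t,t}=0$, there are three cases.

1. If $j=t+k$ with $k\ge1$, the coefficient is at least $\frac1k-\frac1{k+1}=p_k$.
2. If $j=t-k\ge1$ with $k\ge1$, the negative of the coefficient is at most
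$$\sum_{i<k}p_i\Big(\frac1{k-i}-\frac1k\Big)+\sum_{k<i\le T}\frac{p_i}{i-k}\le p_k\sum_{i<k}\Big(\frac1{i+1}+\frac1{k-i}\Big)+p_k\theta\le3\theta p_k.$$
3. The terms with $j\le0$ all equal $D_{t,0}$. Their total coefficient is $-\sum_{s\ne t}1/(s|t-s|)\ge-3\theta/t$, while their total weight in $e_t$ is $1/t$.

So the inner sum is at least $\sum_{j>t}p_{j-t}D_{t,j}-3\theta e_t$. Substitute this into (2.4), and use $\sum_te_t\le3T$ and $p_k\le1/k$. We obtain
$$\sum_{s<t}p_{t-s}(c_{s,t}+D_{s,t})\le10T\theta.$$
The terms $p_{t-s}D_{t,s}$ add at most $\sum_te_t\le3T$. $\square$

**Proposition 2.6.** *We have*
$$\sum_{s<t}p_{t-s}\,h\big(f(W_s),f(W_t)\big)=O(T\theta),\qquad\sum_{t=1}^Th(W_{t-1},W_t^*)=O(T\theta).$$

*Proof.* By Propositions A.1 and A.2,
$$h(f(W_s),f(W_t))\le7(D_{t,s}+D_{s,t})+c_{s,t}.$$
This gives the first bound.

For the second, expand $h(W_s,W_t)=-\langle W_t-W_s,W_t^{-1}-W_s^{-1}\rangle$ using (2.1):
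$$h(W_s,W_t)=\|U_t-U_s\|_F^2+D_{t,s}+D_{s,t}+c_{s,t}-\tfrac12.$$
Take $s=t-1\ge1$. In view of Proposition 2.5, only $\Delta_t=U_t-U_{t-1}$ remains to be bounded. We have $R_t=\sum_{j\ge0}\Delta_{t-j}/(j+1)$. The kernel $1/(1+|s-t|)=\int_0^1a^{|s-t|}\,da$ is positive semidefinite, so
$$\sum_t\langle R_t,\Delta_t\rangle=\frac12\sum_t\|\Delta_t\|_F^2+\frac12\sum_{s,t}\frac{\langle\Delta_s,\Delta_t\rangle}{1+|s-t|}\ge\frac12\sum_t\|\Delta_t\|_F^2.$$
By Cauchy–Schwarz, $\sum_t\|\Delta_t\|_F^2\le4\sum_t\|R_t\|_F^2\le12T$.

For $t=1$, Proposition 2.3 gives $h(I,W_1)\le\operatorname{tr}(S_1+X_1)\le3/\delta$. Replacing $W_t$ by $W_t^*$ changes each term negligibly. $\square$

Step 2 is carried out by a damped Newton method along geodesics. The use of such steps, with $h$ as the measure of progress, is due to Permenter [20]. We also need a bound on the total length of the steps.

**Proposition 2.7.** *Let $Y_0=W_{t-1}$ and $h_0=h(Y_0,W_t^*)$. There is an iteration $Y_0,Y_1,\dots$ that reaches $h(Y_i,W_t^*)\le\zeta^2$ and stops after $O(h_0+\log(1/\zeta))$ steps. Step $i$ applies $\Pi_{Y_i^{-1}}$ once, with error at most $\zeta^3$. Moreover, $h(Y_i,W_t^*)$ decreases, and $\sum_id(Y_i,Y_{i+1})\le4\sqrt{h_0}$.*

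*Proof.* Let $Y$ be the current iterate. Put $Q=Y^{-1/2}W_t^*Y^{-1/2}$, $h=h(Y,W_t^*)$ and $\tilde C^\pm=Y^{\mp1/2}C_t^\pm Y^{\mp1/2}$. Define
$$M_*=\tilde C^+-I-\Pi_{Y^{-1}}(\tilde C^++\tilde C^--2I).$$
Then $Q-I-M_*$ lies in the range of $\Pi_{Y^{-1}}$, and $Q^{-1}-I+M_*$ is orthogonal to that range. Hence
$$\langle M_*,Q-Q^{-1}\rangle=h+\|M_*\|_F^2.\tag{2.5}$$
Also, $\|Q-Q^{-1}\|_F^2\le h^2+4h$. It follows from (2.5) that $\|M_*\|_F^2\le h^2+4h$, and that $h\le6\|M_*\|_F^2$ whenever $\|M_*\|_F\le1/2$.

Let $M$ be the computed value of $M_*$, and let $a=\|M\|_F$. We stop if $a\le\zeta/4$. By the last two inequalities, stopping implies $h\le\zeta^2$, and it must occur once $h\le\zeta^2/200$.

If $a>\zeta/4$, the error $\zeta^3$ is small enough that (2.5) gives $\langle M,Q-Q^{-1}\rangle\ge\frac34(h+a^2)$. Set
$$\alpha=\frac1{2+a^2},\qquad E=\operatorname{arcsinh}(\alpha M),\qquad Y'=Y^{1/2}e^EY^{1/2}.$$
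We have $\cosh E\preceq I+\alpha^2M^2/2$, and $Q+Q^{-1}-2I$ is positive semidefinite with trace $h$. So $h'=h(Y',W_t^*)$ satisfies
$$\begin{aligned}h'&=\langle\cosh E,Q+Q^{-1}\rangle-\alpha\langle M,Q-Q^{-1}\rangle-2n\\&\le h+\alpha^2a^2(1+h/2)-\tfrac34\alpha(h+a^2)\ \le\ h-\tfrac14\alpha(h+a^2).\end{aligned}$$
The decrease is at least $\frac14\min(h/2,1)$, which bounds the number of steps. Finally,
$$d(Y,Y')\le\alpha a\le\frac{\alpha(h+a^2)}{2\sqrt h}\le\frac{2(h-h')}{\sqrt h}\le4(\sqrt h-\sqrt{h'}).\qquad\square$$

We now combine these results to build the schedule. Consider a tree of positive definite matrices with root $I$ and three kinds of other nodes.

1. For each dyadic block $\mathcal I_{l,b}=((b-1)2^l,b2^l]\subseteq\{1,\dots,T\}$, take the average of $f(W_s)$ over the block. Its parent is the root if $b=1$, and the node of $\mathcal I_{l+1,\lfloor b/2\rfloor}$ otherwise. The parent block never ends later than the child, so these nodes can be created online.
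2. For each $t$, take the Newton starting point $Y_0=W_{t-1}$. Its parent is the node $f(W_{t-1})$ of the block $\{t-1\}$, or the root if $t=1$. Parent and child agree within a factor 2.
3. Take every other Newton iterate $Y_i$. Its parent is $Y_{i-2^l}$, where $2^l$ is the largest power of two dividing $i$.

By Propositions 2.6 and 2.7, the tree has $\tilde O(\sqrt n)$ nodes. Its depth is at most some $D=\tilde O(1)$ known in advance. All nodes and their inverses have norm $(2n)^{O(1)}$.

We claim that the edges of the first and third kinds satisfy
$$\sum d(\text{child},\text{parent})^2=\tilde O(\sqrt n).\tag{2.6}$$
For the first kind, use Proposition A.1: $d^2\le h$, and $h$ is convex in each argument. A block with $b=1$ contributes at most the average of $\operatorname{tr}(S_s+X_s)$ over the block, which is at most $3/\delta$ by Proposition 2.3. Any other block $\mathcal I$ and its parent $\mathcal J$ lie within $3\cdot2^l$ consecutive integers. Their edge therefore contributes at most
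$$\frac1{2\cdot4^l}\sum_{s\in\mathcal I,\,t\in\mathcal J}h(f(W_s),f(W_t))\le\frac92\sum_{\substack{s\in\mathcal I,\,t\in\mathcal J\\ s\ne t}}p_{|t-s|}\,h(f(W_s),f(W_t)).$$
Each ordered pair $(s,t)$ occurs at most once per level $l$, so Proposition 2.6 applies.

For the third kind, fix $t$ and $l$. The edges span disjoint stretches of the Newton path, so they contribute at most $16\,h(W_{t-1},W_t^*)$. Summing over $t$ and $l$ proves (2.6).

Now go down the tree and apply Proposition A.3 to the inverses of the nodes. Use tolerance $b=\log2$ on edges of the second kind and $b=1/D$ on the others. A path from the root has at most one edge of the second kind, so each node $Y$ receives a matrix $K\approx_{2e}Y^{-1}$, and $2e<6$. Edges of the second kind cost no rank. Any other edge costs rank at most $D^2d(\text{child},\text{parent})^2$. Splitting each edge into $O(\log2n)$ steps of ratio at most 2, we get a schedule of length and rank $\tilde O(\sqrt n)$.

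Each node takes $\tilde O(n^\omega)$ operations. The convolutions $\bar U_t$ take $\tilde O(Tn^2)$ operations in total [8]: when the left half of a dyadic block is complete, add its contribution to the right half by an FFT for each matrix entry. This proves Theorem 1.4. $\square$

### 2.3 Proof of Theorem 1.5

In this section, $A_j$ stands for $F^TA_jF$ until we count operations. We keep the following data.

1. An orthogonal projection $P$, initially $I$, whose range only shrinks. Every revealed $K_i$ satisfies $(K_i-I)P=0$. It follows that $K_i\succeq P$ and $K_i^{1/2}P=P$.
2. The exact differences $H(K_i)-H(I)$ and $H(I)-H(P)$. We never compute $H(I)$ itself.
3. The vectors $v_{ab}=(g_a^TPA_jPg_{ab})_{j\le m}$ for $1\le a,b\le q$. Here $g_a$ and $g_{ab}$ are independent vectors of random signs, drawn once, and $q=\tilde O(\sqrt N)$ is sufficiently large.

The preconditioner for a scheduled matrix $K$ is
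$$\tilde H(K,P)=H(K)-H(P)+\frac1{q^2}\sum_{a,b}v_{ab}v_{ab}^T.$$
Its quality is governed by
$$\Lambda(K,P)=\sum_jB_j^2,\qquad B_j=\sum_k\big(H(K)^{-1/2}\big)_{jk}\,PA_kP.$$
The Gram matrix of the $B_j$ is $G=H(K)^{-1/2}H(P)H(K)^{-1/2}\preceq I$. In particular, $\operatorname{tr}\Lambda\le m$.

**Proposition 2.8.** *Fix $K$ and $P$ independently of the random signs. If $\|\Lambda(K,P)\|\le8\sqrt N$, then whp $\tilde H(K,P)\approx_2H(K)$.*

*Proof.* Let $J_a=[B_1g_a,\dots,B_mg_a]$. Then $\mathbb E J_a^TJ_a=G$ and $\mathbb E J_aJ_a^T=\Lambda$. By Theorem B.1, whp $\|J_a\|^2=\tilde O(\sqrt N)$. Applied to $J_a$ viewed as a long vector, the same theorem gives $\|J_a\|_F^2=\tilde O(m)$. By Proposition B.3, $q^{-1}\sum_aJ_a^TJ_a$ is whp within $1/8$ of $G$.

Now condition on the $g_a$. The vectors $H(K)^{-1/2}v_{ab}=J_a^Tg_{ab}$ are independent and have covariances $J_a^TJ_a$. By Theorem B.1, their squared norms are whp $\tilde O(m)$. There are $q^2$ of them, so Proposition B.3 shows that their empirical second moment is within $1/8$ of $q^{-1}\sum_aJ_a^TJ_a$. Hence $H(K)^{-1/2}\tilde H(K,P)H(K)^{-1/2}$ is within $1/4$ of $I$. $\square$

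**Proposition 2.9.** *If $P'\preceq P$ are projections, then $\Lambda(K,P')\preceq P'\Lambda(K,P)P'$. If $K'\approx_2K$, then $\Lambda(K',P)\preceq4\Lambda(K,P)$.*

*Proof.* The first claim follows from $(P'B_jP')^2\preceq P'B_j^2P'$. For the second, $\Lambda(K,P)$ is the image of $H(K)^{-1}$ under the positive linear map $\Omega\mapsto\sum_{j,k}\Omega_{jk}PA_jPA_kP$. By Proposition A.4, $H(K')^{-1}\preceq4H(K)^{-1}$. $\square$

We can estimate $\Lambda$ using projections alone. Let $\Gamma$ have independent random signs as its coordinates in an orthonormal basis of the symmetric matrices. Let $Y=P\,\Pi_K(\Gamma)P$. Expanding $\Pi_K(\Gamma)$ in an orthonormal basis of $K^{1/2}LK^{1/2}$ shows that $\mathbb E Y^2=\Lambda$. By Theorem B.1, whp $\|Y\|^2=\tilde O(\|\Lambda\|+1)$. By Proposition B.3, the average $\hat\Lambda$ of $\tilde O(1)$ fresh samples of $Y^2$ satisfies, whp,
$$\|\hat\Lambda-\Lambda\|\le(\|\Lambda\|+1)/100.\tag{2.7}$$
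This remains true when each projection has error $\zeta^3$.

**Algorithm 2.10 (Peeling at $K$).**

1. Compute $\hat\Lambda$ and $a=\|\hat\Lambda\|$. If $a\le\sqrt N$, stop.
2. Remove from the range of $P$ all eigenvectors of $\hat\Lambda$ with eigenvalue at least $a/2$. Return to Step 1.

**Proposition 2.11.** *Suppose (2.7) holds every time. Then peeling stops after $O(\log N)$ rounds with $\|\Lambda(K,P)\|\le2\sqrt N$. Over the whole schedule, peeling removes $\tilde O(\sqrt N)$ dimensions.*

*Proof.* The bound at stopping is immediate from (2.7). If $a>\sqrt N$, then (2.7) gives $\|\hat\Lambda-\Lambda\|\le a/40$. By Proposition 2.9, Step 2 reduces $\|\Lambda\|$ from at least $39a/40$ to at most $21a/40$. Since $\|\Lambda\|\le m$, there are $O(\log N)$ rounds.

To count the dimensions, we use a determinant potential, as in online row sampling [5]. Let $\kappa=(2n)^{-2c_1}$ and
$$\Psi(P)=\log\det\big(H(P)+\kappa H(I)\big).$$
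This never increases, and its total decrease is at most $m\log(1+1/\kappa)=\tilde O(m)$. For every scheduled $K$, we have $H(P)+\kappa H(I)\preceq2H(K)$.

Suppose a round replaces $P$ by $P'$ and removes $r$ dimensions. By concavity of $\log\det$,
$$\begin{aligned}2\big(\Psi(P)-\Psi(P')\big)&\ge\operatorname{tr}\big[H(K)^{-1}(H(P)-H(P'))\big]=\sum_j\big(\|B_j\|_F^2-\|P'B_jP'\|_F^2\big)\\&\ge\operatorname{tr}\big[(P-P')\Lambda\big]\ge r\Big(\frac a2-\frac a{40}\Big)\ge\frac{r\sqrt N}4.\end{aligned}$$
So the total of the $r$ is $\tilde O(m/\sqrt N)=\tilde O(\sqrt N)$. $\square$

We now describe the whole procedure. First peel at $K_0=I$, using the given approximation of $H(I)$ as the preconditioner, and form the vectors $v_{ab}$.

When $K_i$ is revealed with parent $K_{i'}$, remove the range of $P(K_i-K_{i'})$ from the range of $P$. This makes $(K_i-I)P=0$. By Propositions 2.9 and 2.11, $\|\Lambda(K_i,P)\|\le8\sqrt N$. We can therefore use $\tilde H(K_i,P)$ to peel at $K_i$. From then on $\|\Lambda(K_i,P)\|\le2\sqrt N$, since $P$ only shrinks.

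A call that names $K_i$ has $H(K)\approx_{36}H(K_i)$. We answer it by solving (1.3) with Richardson's iteration, preconditioned by $\tilde H(K_i,P)$. At the end, we return $\tilde H(I,P)$.

*Independence.* Proposition 2.8 requires $K$ and $P$ to be independent of $g_a,g_{ab}$. We arrange this by the noise device of Lee and Sidford [13]. Compute every projection, including those used in peeling, to accuracy $\zeta^3(\epsilon/N)^c$ for a large constant $c$. Then add independent noise, uniform on $[-\zeta^3/(2n),\zeta^3/(2n)]$, to each orthonormal coordinate. The total error is at most $\zeta^3$.

Consider an ideal run in which the noise is added to the exact projection. In this run, all the $K_i$ and $P$ are independent of $g_a,g_{ab}$. By a union bound, whp every estimate (2.7) holds and every preconditioner is valid. When the preconditioner is valid, the real and ideal answers differ by at most $n^2(\epsilon/N)^c$ in total variation. Coupling the answers one after another, we see that the two runs agree whp.

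*Cost of the projections.* There are $\tilde O(\sqrt n)$ projections. For each, assembling and inverting the preconditioner costs $\tilde O(N^\omega)$, and the iteration costs $\tilde O(\mathrm{nnz}+N^\omega)$.

*Cost of forming the $v_{ab}$.* Return to the original sparse matrices $A_j$. All the vectors $FPg_a$ and $FPg_{ab}$ can be computed in $\tilde O(N^\omega)$ operations. For each $a$, form the probe $J(FPg_a)$ and multiply it by the $q\times n$ matrix with rows $(FPg_{ab})^T$. Since $N\le2n^2$, this product splits into $\tilde O(n)$ square products of side $\lceil\sqrt N\rceil$. The total is
$$\tilde O\big(\sqrt N\,\mathrm{nnz}+nN^{(\omega+1)/2}+N^\omega\big)=\tilde O(\sqrt N\,\mathrm{nnz}+\sqrt n\,N^\omega).$$

*Cost of the updates.* Suppose $K$ or $P$ changes by $\sum_{i\le r}\lambda_iz_iz_i^T$. We form the $r$ probes $F^TJ(Fz_i)$ and update the exact differences by Proposition A.4.

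When $P'=P-\sum_iz_iz_i^T$, the vectors $v_{ab}$ are updated through the identity
$$g^TPAPg'-g^TP'AP'g'=\sum_i\big((z_i^Tg)Pg'+(z_i^Tg')P'g\big)^TAz_i,$$
which holds for every symmetric $A$. So their change is the product of a $q^2\times rn$ matrix with the $rn\times m$ stack of probes.

Each product above has shape either $n\times n\times rm$ or $\tilde O(N)\times rn\times m$. Splitting into square blocks, we find that the update costs
$$\tilde O\big(r\,\mathrm{nnz}+(1+rn/N)N^\omega\big).$$
There are $\tilde O(\sqrt n)$ updates. By Proposition 2.11, their ranks add up to $\tilde O(\sqrt N)$. Since $n/\sqrt N\le\sqrt n$, the total cost is as claimed. $\square$

## 3 Conclusion and future work

When $m=O(n)$, a semidefinite program can be solved to high accuracy with $\tilde O(\sqrt n)$ passes over its nonzero entries and $\tilde O(\sqrt n)$ dense matrix operations of size $O(n)$. Two facts make this possible. The scaling matrix needs to change only by total rank $\tilde O(\sqrt n)$ in each phase (Theorem 1.4), and the Schur complement can then be preconditioned from $\tilde O(\sqrt{m+n})$ probes (Theorem 1.5).

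Several questions remain.

1. For $m\gg n$, can the number of passes be reduced from $\tilde O(\sqrt m)$ to $\tilde O(\sqrt n)$? More probes of the same kind are unlikely to achieve this, because $L$ may consist of all symmetric matrices on a subspace of dimension about $\sqrt{2m}$.
2. Can the method be combined with the techniques of [23] to get a single bound that is best for both sparse and dense input?
3. We have counted arithmetic operations only. An analysis in finite precision, and an implementation, are left for future work.

## Appendix A. Linear algebra

**Proposition A.1.**

1. *The function $d$ is a metric, $d(Y^{-1},Y'^{-1})=d(Y,Y')$, and $d^2\le h$. The function $h$ is convex in each argument.*
2. *If $\sum_kf_k(a)g_k(b)\ge0$ for all $a,b>0$, then $\sum_k\langle f_k(Y),g_k(Y')\rangle\ge0$ for all $Y,Y'\succ0$.*

*Proof.* The function $d$ is the usual Riemannian distance [3, Chapter 6]. The bound $d^2\le h$ follows from $\log^2a\le a+a^{-1}-2$. Convexity follows from the operator convexity of inversion.

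Part 2 is Klein's inequality. If $(a_i,v_i)$ and $(b_j,v_j')$ are orthonormal eigenpairs of $Y$ and $Y'$, then the sum equals $\sum_{i,j}(v_i^Tv_j')^2\sum_kf_k(a_i)g_k(b_j)$. $\square$

**Proposition A.2.** *The functions $u$ and $z$ of Section 2.2 are continuous and strictly increasing, and $u$ has range $(-\beta,\beta)$. For $a,b>0$, with $h(a,b)=a/b+b/a-2$,*
$$h(f(a),f(b))\le7\,(u(a)-u(b))(z(a)-z(b))+s(a)x(b)+s(b)x(a).$$

*Proof.* The claim for $z$ is clear. The claim for $u$ follows from
$$u=\frac{2\beta\operatorname{sign}(y)}{\sqrt{1+4/\xi}+\sqrt{1+4\sigma/\xi}}\qquad(w\ne1).$$

The inequality is trivial when $a,b\in[1/2,2]$. Otherwise, $\max(|y(a)|,|y(b)|)\ge3/2$. Write $\Delta$ for the difference between the values at $a$ and $b$. From $z^2=\xi^2+4\sigma\xi$ and $y^2=\xi^2+4\xi$,
$$\frac{dz}{dy}=\frac{\xi+2\sigma}{|z|}\cdot\frac{|y|}{\xi+2}\ge\frac{|y|}{\sqrt{y^2+4}}.$$
The right side is at least $1/3$ where $|y|\ge3/4$, and this covers at least a quarter of the interval between $y(a)$ and $y(b)$. Thus $|\Delta z|\ge|\Delta y|/12$. Since $y=2u+z$, we get $|\Delta u|\le6|\Delta z|$.

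Finally, $\log f$ is 1-Lipschitz as a function of $\log w$. By (2.1),
$$h(f(a),f(b))\le h(a,b)=(\Delta u)^2+\Delta u\,\Delta z+s(a)x(b)+s(b)x(a)-2\sigma^2.\qquad\square$$

The next two facts are standard in the maintenance of slack matrices; see for example [10].

**Proposition A.3.** *Let $\tilde K\approx_{e^a}K$ and $K'\succ0$. For $b>0$, let $r$ be the number of eigenvalues of $K^{-1}K'$ outside $[e^{-b},e^b]$, so that $r\le d(K,K')^2/b^2$. In $\tilde O(n^\omega)$ operations, we can find a symmetric $E$ of rank at most $r$ such that*
$$\tilde K^{1/2}e^E\tilde K^{1/2}\approx_{e^{a+b}}K'.$$
*Any two of the matrices $\tilde K^{1/2}e^{tE}\tilde K^{1/2}$, $0\le t\le1$, differ by rank at most $r$.*

*Proof.* By the min-max theorem, $\log(\tilde K^{-1/2}K'\tilde K^{-1/2})$ has at most $r$ eigenvalues outside $[-a-b,a+b]$. Let $E$ be the part of its spectral decomposition that belongs to these eigenvalues. $\square$

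**Proposition A.4.** *If $0\preceq K\preceq\kappa K'$, then $H(K)\preceq\kappa^2H(K')$. If $E=\sum_{i\le r}\lambda_iz_iz_i^T$, then*
$$H(K+E)-H(K)=\sum_{i\le r}\lambda_iJ(z_i)^T(2K+E)J(z_i).$$

*Proof.* Let $A=\sum_jy_jA_j$. Then
$$y^TH(K)y=\operatorname{tr}(KAKA)\le\kappa\operatorname{tr}(K'AKA)\le\kappa^2\operatorname{tr}(K'AK'A).$$
In the second statement, both sides are symmetric and have quadratic form $\operatorname{tr}(EA(2K+E)A)$. $\square$

## Appendix B. Probabilistic tools

We use two inequalities from Tropp [24].

**Theorem B.1.** *Let $Y=\sum_i\varepsilon_iM_i$, where the $M_i$ are fixed $d_1\times d_2$ matrices and the $\varepsilon_i$ are independent random signs. Let $v=\max(\|\mathbb EYY^T\|,\|\mathbb EY^TY\|)$. Then*
$$\mathbb P(\|Y\|\ge t)\le(d_1+d_2)\,e^{-t^2/(2v)}.$$

**Theorem B.2.** *Let $Y_i$ be independent symmetric $d\times d$ matrices with mean zero and $\|Y_i\|\le\rho$. Let $v=\|\sum_i\mathbb EY_i^2\|$. Then*
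$$\mathbb P\Big(\Big\|\sum_iY_i\Big\|\ge t\Big)\le2d\exp\Big(-\frac{t^2/2}{v+\rho t/3}\Big).$$

In the next statement, "polynomial" means at most $(N/\epsilon)^{O(1)}$.

**Proposition B.3.** *Let $Y_1,\dots,Y_k$ be independent positive semidefinite matrices. Assume that $k$, their dimension and their norms are always polynomial. Suppose that $\|Y_i\|\le\rho$ whp, and that $\|k^{-1}\sum_i\mathbb EY_i\|\le\nu$ with $\nu\ge1$. For every constant $0<\gamma<1$, there is a constant $c$ such that $k\ge c(\rho/\nu)\log(N/\epsilon)$ implies, whp,*
$$\Big\|\frac1k\sum_i(Y_i-\mathbb EY_i)\Big\|\le\gamma\nu.$$

*Proof.* Replace $Y_i$ by zero when its norm exceeds $\rho$. Whp no matrix is changed, and the polynomial bound on the norms shows that each mean changes by at most $\gamma/2$. After centering, the truncated matrices have norm at most $\rho$ and variance parameter at most $\rho k\nu$. Apply Theorem B.2 with $t=\gamma\nu k/2$. $\square$

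In our applications, the polynomial bound on the norms holds because the random inputs are signs.
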